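\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem*{thma}{Theorem A}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\A}{\mathcal A}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{An Obstruction to Injectivity for Holomorphic Curves in $\C^*\times\C^*$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that some open Riemann surfaces have no proper holomorphic embedding in $\C^*\times\C^*$. One is the affine curve $y^2=x^5-1$. In fact, a proper injective curve of positive genus with one puncture is carried by a limit of automorphisms to a curve given by abelian integrals, and its compactification covers an elliptic curve.
\end{abstract}

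\maketitle

\section{Introduction}

Let $\phi$ be a holomorphic curve in a complex surface. For disks in $\C^n$, Chuaqui, Duren and Osgood \cite{cdo} extended Nehari's theorem to a sufficient condition for injectivity. Their extremal example $(ce^{\pi z},e^{-\pi z})$ lies in $\C^*\times\C^*$, and it closes up when its logarithm changes by a period. We consider the opposite question in that surface: what does injectivity force?

On the disk, Nehari's criterion has a necessary counterpart in Kraus's bound for the Schwarzian derivative. For curves in a surface the basic question is whether injectivity restricts even the conformal type. The problem of Forster and of Bell and Narasimhan \cite{fo,bn} asks whether every open Riemann surface embeds properly in $\C^2$. There are many positive results, for instance \cite{fw} for $\C^2$ and \cite{ri} for $\C\times\C^*$. Andrist and Wold \cite{aw} proved that every open Riemann surface immerses properly in each Stein manifold of dimension at least two with the density or volume density property, and embeds properly when the dimension is at least three. This applies to $(\C^*)^n$, $n\ge2$. We show that their embedding theorem fails in dimension two.

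Throughout, $S$ is a compact Riemann surface of positive genus, $p\in S$, and $S'=S\setminus\{p\}$. We identify $\C^*\times\C^*$ with $X=\C^2/\Z^2$.

\begin{theorem}\label{t1}
If there is a proper injective holomorphic map $S'\to\C^*\times\C^*$, then $S$ admits a nonconstant holomorphic map to an elliptic curve. In particular, in every genus $g\ge2$ there are open Riemann surfaces with no proper holomorphic embedding in $\C^*\times\C^*$.
\end{theorem}

Nothing is assumed about growth or homotopy class. Theorem \ref{t1} follows from a description of all such maps.

\begin{theorem}\label{t2}
Let $\phi:S'\to X$ be proper, injective and holomorphic. There is an injective holomorphic map $A:X\to X$, a locally uniform limit of automorphisms, such that
\[
A\circ\phi=\Big(\int\alpha,\int\beta\Big)\pmod{\Z^2}.
\]
Here $\alpha,\beta$ are meromorphic differentials on $S$ with their only pole at $p$, and $\beta-\tau\alpha$ is holomorphic and nonzero for some $\tau$ with $\Im\tau>0$.
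\end{theorem}

Conversely, every map of this form is proper. These curves are algebraic for Serre's structure on $X$ as an affine bundle over $\C/(\Z+\tau\Z)$; see \cite[Ch.~VI]{ha}. Thus Theorem \ref{t2} is a transcendental relative of the Abhyankar--Moh theorem \cite{am}. We do not settle the problem for $\C^2$, since our proof depends on the lattice.

The proof has three parts. We first simplify a large piece of the curve by shears, in the spirit of degree reduction for polynomial curves. Properness lets us carry along a tube that misses the far part of the curve, and the hull of this tube keeps the shears from collapsing the curve. Next, an argument of Wiman--Valiron type (see \cite{wv}) produces large, nearly parallel sheets of nonreal slope. Finally, Brody's reparametrization \cite{br} propagates these sheets to all smaller scales, which forces the automorphisms to converge.

The letters $C,c$ denote positive constants that may depend on $\phi$. We pass to subsequences without further mention.

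\section{Holomorphic Curves and Their Translates}

We use Landau's theorem in the following form.

\begin{lemma}\label{landau}
Let $h$ be holomorphic in $\D$ and let $b>0$.

(a) If $t_1,t_2$ are holomorphic, $h-t_k$ has no zeros, $|t_1-t_2|\ge b$ and $|t_k-h(0)|\le100b$, then $|h'(0)|\le Cb$.

(b) Suppose that for every real $x$ there is a holomorphic $t$ such that $|t-x|\le b$ and $h-t$ has no zeros. Then $|h'(0)|\le C(b+|\Im h(0)|)$.
\end{lemma}

\begin{proof}
For (a), the function $(h-t_1)/(t_2-t_1)$ omits $0$ and $1$. For (b), use $x=\Re h(0)$ and $x=\Re h(0)+3(b+|\Im h(0)|)$.
\end{proof}

If the hypothesis of (b) holds on a domain, then along a path of Kobayashi length $d$ the function $h$ changes by at most $e^{Cd}-1$ times the initial value of $b+|\Im h|$.

Write $(f,g)$ for the coordinates of $\C^2$. The \emph{covering radius} of a lattice in $\R^2$ is the largest distance from a point to the lattice.

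\begin{lemma}\label{limit}
Let $B_j\in GL_2(\R)$, and suppose the covering radius of $B_j\Z^2$ tends to $0$. Let $\varphi_j,\psi_j$ be holomorphic curves such that $\varphi_j(z)-\psi_j(w)-m$ has isolated zeros for at most one $m\in\Z^2$. Suppose that, after real translations, $B_j\varphi_j\to\varphi$ and $B_j\psi_j\to\psi$.

(a) If $\Im\varphi(z)=\Im\psi(w)$, then $\varphi'(z)\wedge\psi'(w)=0$.

(b) If $\varphi=\psi$ is defined on $\C$ or on $S'$, its image lies in a complex line.
\end{lemma}

\begin{proof}
If (a) failed, $B_j(\varphi_j-\psi_j)$ would map a neighborhood of $(z,w)$ biholomorphically onto a set containing a ball of fixed radius with real center. That ball contains many points of $B_j\Z^2$.

For (b), suppose the slope $dg/df$ is not constant. Since the domain is parabolic, the slope is real along an analytic arc. Near a generic point of the arc the curve is a graph $g=\gamma(f)$ with $\gamma''\ne0$. If the arc is horizontal in the $f$-plane, then $\Im f$ and $\Im\gamma$ are constant on it while $\gamma'$ is not. Otherwise $\Im\gamma$ has a local extremum on a horizontal line crossing the arc, so it takes the same value at two points where $\Im\gamma'$ has opposite signs. Both cases contradict (a).
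\end{proof}

A nonreal direction can be brought by $GL_2(\Z)$ to a slope $\tau$ with $|\Re\tau|\le1/2$ and $L=\Im\tau\ge\sqrt3/2$. The associated \emph{frame} consists of the functions
\[
u=\frac{g-\bar\tau f}{L},\qquad v=\frac{g-\tau f}{L},\qquad W=u-\bar v .
\]
Thus $u-v=2if$, and $W$ is an invertible real linear function of $(\Im f,\Im g)$. In the coordinates $(u,v)$ the real vectors are $(\bar\lambda,\lambda)$. The lattice corresponds to $\lambda\in\Gamma=(\Z+\tau\Z)/L$, whose covering radius is less than $1$. A tilde indicates that a map is written in these coordinates, and slope in a frame means $dv/du$.

Let $\Sigma\subset\C^2$ be the preimage of a proper injective curve in $X$. It is a locally irreducible analytic curve, invariant under $\Z^2$. Hence, for nonconstant curves $\varphi,\psi$ in $\Sigma$,
\begin{equation}\label{iso}
\varphi(z)-\psi(w)-m\ \text{ has no isolated zeros},\qquad m\in\Z^2 .
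\end{equation}
Fix a small absolute constant $\varepsilon_0\le1/100$. For $|y|\ge10^4$, a \emph{sheet at $y$} is a graph $v=\gamma(u)$, $|u-u_0|<|y|/10$, contained in $\Sigma$, with $|\gamma'|\le\varepsilon_0$ and $W(u_0,\gamma(u_0))=y$. We choose one when possible and put $\mu(y)=\gamma'(u_0)$.

\begin{lemma}\label{trans}
Suppose there is a sheet at $y$. Let $(u,v):\D\to\Sigma$ be holomorphic, with $W=y$ at $0$ and $|u-u(0)|\le|y|/20$. Then $|v'(0)-\mu(y)u'(0)|\le C$.
\end{lemma}

\begin{proof}
The two centers differ by a real vector $(\bar x,x)$. Put $t_\lambda=\gamma(u-\bar\lambda)+\lambda$. Choose three points $\lambda\in\Gamma$ within $10$ of $x$, at mutual distances at least $3$. By \eqref{iso} each $v-t_\lambda$ is zero-free or identically zero, and the latter happens at most once. Apply Lemma \ref{landau}(a) to $v-t_x$ and two of the functions $t_\lambda-t_x$.
\end{proof}

\begin{lemma}\label{ann}
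Suppose there is a sheet at every $y$ with $s_*<|y|<s^*$. Let $\delta_k$ and $m_k$ be the oscillation of $\mu$ and the supremum of $|\mu|$ on the part of this annulus where $2^{k-1}\le|y|\le2^{k+2}$. Let $\delta_-$ and $\delta_+$ be the oscillations on the parts where $|y|<2^{10}s_*$ and $|y|>2^{-10}s^*$. Then, with indices ranging over the annulus,
\begin{align}
\delta_k&\le C\sum_i2^{-|k-i|}(m_i\delta_i+2^{-i})+C\delta_-\frac{s_*}{2^k}+C\delta_+\frac{2^k}{s^*},\label{a1}\\
\delta_k&\le C\Big(\delta_-+\frac1{s_*}\Big)\Big(\frac{s_*}{2^k}\Big)^{3/4}+C\delta_+\Big(\frac{2^k}{s^*}\Big)^{3/4}.\label{a2}
\end{align}
\end{lemma}

\begin{proof}
Both bounds are trivial near the ends. Take a sheet $\gamma$ at $y_0$, where $2^k\le|y_0|\le2^{k+1}$. By Lemma \ref{trans}, $\gamma'=\mu(W)+O(2^{-k})$ on its inner half. Hence $|\gamma''|\le C2^{-k}(\delta_k+2^{-k})$ on its inner quarter, and there $W-y_0=u-u_0+O(2^km_k+1)$. So for $|y-y_0|\le|y_0|/100$,
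\[
\mu(y)=\gamma'(u_0+y-y_0)+O(m_k\delta_k+2^{-k}).
\]
Patch these holomorphic functions of $y$ with a partition of unity at scale $|y|$. We obtain a smooth $\mu_1$ such that $|\mu-\mu_1|+|y|\,|\bar\partial\mu_1|$ is bounded by the sum of the above errors for the indices $k-1,k,k+1$.

Apply the Cauchy--Pompeiu formula to $\mu_1$ on $16s_*<|y|<s^*/16$. The $i$-th dyadic annulus contributes to the oscillation on the $k$-th with weight $C2^{-|k-i|}$. In each boundary integral we may subtract a constant from $\mu_1$. This gives \eqref{a1}. Now divide by the right side of \eqref{a2} and maximize over $k$. Since $m_i\le\varepsilon_0$, the terms $m_i\delta_i$ are absorbed, and \eqref{a2} follows.
\end{proof}

\section{The Hull of a Thin Tube}

Hulls are taken with respect to the holomorphic functions on $X$, that is, the $\Z^2$-periodic entire functions.

\begin{lemma}\label{hull}
Let $L=\Im\tau\ge1/2$, $0<\varepsilon\le1/2$ and $R\ge C\log(1/\varepsilon)$. Let $\gamma$ be holomorphic with $|\gamma|\le L$ for $|w|\le2R$. Then the hull of
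\[
\{(w,\tau w+\gamma(w)+\zeta):|w|\le2R,\ |\zeta|\le\varepsilon\}
\]
contains $T=\{(w,\tau w+Lz):|w+\Im z|\le R\}$. This set is invariant under $\R^2$ and has volume $\pi R^2L$ in $X$.
\end{lemma}

\begin{proof}
The last assertion holds because the real and imaginary parts of $w+\Im z$ are $(\Im g-\Re\tau\Im f)/L$ and $\Im f$.

Let $h$ be periodic with $|h|\le1$ on the tube, and suppose $m=\max_T|h|>1$. Write
\[
H(w,z)=h(w,\tau w+\gamma(w)+Lz)=\sum h_k(z)w^k .
\]
By periodicity, $|H|=m$ at some point with $|w|\le R+1$ and $|z|\le3$. Cauchy's estimates give $|h_k|\le m(R-20)^{-k}$ for $|z|\le19$. They also give $|h_k|\le(2R)^{-k}$ on the disks $|z-q/L|\le\varepsilon/L$, where $q\in\Z$ and $0\le q\le L$.

The uniform probability measure on the boundaries of these disks has Green potential at most $C\log(1/\varepsilon)$ in $|z|<19$, and at least $c$ on $|z|\le3$. So the disks have harmonic measure at least $\theta=c/\log(1/\varepsilon)$ as seen from $|z|\le3$. By the two-constants theorem,
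\[
m\le m^{1-\theta}\sum_k\Big(\frac{R+1}{2^\theta(R-20)}\Big)^k .
\]
The series converges and does not depend on $h$. Replacing $h$ by a high power gives a contradiction.
\end{proof}

\begin{lemma}\label{tube}
Let $\Phi$ be a holomorphic map of the unit ball of $\C^2$ into $\C^2$, injective modulo $\Z^2$, and let $M\ge C$. Suppose that in some frame $|\widetilde\Phi-\widetilde\Phi(0)|\le M^{1.1}$, and that in some unit direction at $0$ we have $|u'|\ge M^{0.9}$ and $|v'|\le|u'|/4$. If $|\det D\Phi|\ge1/M$, then the hull of the image has volume at least $cM^{1/5}L$.
\end{lemma}

\begin{proof}
Assume $\Phi(0)=0$. Let $t$ be a unit linear coordinate vanishing in the given direction, and let $\tau'$ be the value of $dg/df$ in that direction. Then $\Im\tau'\ge3L/5$ and $|\tau'-\tau|\le CL$.

By Cauchy's estimates, $(w,t)=(f,t)$ are coordinates for $|w|\le cM^{0.7}$, $|t|\le cM^{-0.4}$. In these coordinates $|g_{ww}|\le CLM^{-0.3}$ and $|g_t|\ge M^{-C}$. So $|g(w,0)-\tau'w|\le\Im\tau'$ for $|w|\le2M^{0.1}$.

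The function $t\mapsto g(w,t)-g(w,0)$ omits $1$ and $2$. By Schottky's theorem it is bounded by $C$ on half of its disk, and therefore it covers a disk of radius $M^{-C}$ about $0$. Apply Lemma \ref{hull} with $R=M^{0.1}$.
\end{proof}

\section{Reduction by Shears}

From now on $\phi$ is as in Theorem \ref{t2}. Choose a coordinate $z$ near $p$, with $z(p)=\infty$ and range $|z|>1/2$. Let $S_\rho$ be the complement of $\{|z|\ge\rho\}$. Fix $p_0\in S_1$ with $\phi'(p_0)\neq0$, and translate so that $\phi(p_0)=0$.

Let $\mathcal G$ be the group generated by $GL_2(\Z)$ and the shears $(f,g)\mapsto(f,g-l(f))$, where $l$ is a trigonometric polynomial of period $1$ with $l(0)=0$. Its elements induce volume preserving automorphisms of $X$.

For $A\in\mathcal G$ put $F=A\circ\phi$. Then $\Im F$ is harmonic on $S'$ and vanishes at $p_0$. Since the circles $|z|=\rho$ bound in $S'$, the map $F$ has single-valued lifts to $\C^2$ on the end. Let $F^\circ$ be such a lift minus the real vector that makes the mean of its real part on these circles zero. For $\xi\in\R^2$ and $H=\sup_{S_\rho}|\Im\xi\cdot F|$ we have
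\begin{equation}\label{schwarz}
\max_{|z|=\rho'}|\xi\cdot F^\circ|\le\frac{C\rho'}{\rho-\rho'}\,H,\qquad1\le\rho'<\rho,\quad\rho\ge4 .
\end{equation}
Indeed, comparing Fourier series on $|z|=1$ and $|z|=\rho$ bounds the $k$-th Laurent coefficient by $CH\rho^{-k}$ for $k\ge1$. Subtract from $\Im\xi\cdot F$ the imaginary part of these terms, cut off in $1<|z|<2$. The remainder extends smoothly to $S$, vanishes at $p_0$ and has Laplacian $O(H/\rho)$, so it is $O(H/\rho)$. This proves \eqref{schwarz}. By the three circles theorem, the maximum of $|\xi\cdot F^\circ|$ on $|z|=\rho$ is then increasing for $\rho\ge C$.

Let $n$ be large. On the unit ball of $\C^2$ define
\[
\iota(z_1,z_2)=(nz_1,\ inz_1+z_2/4),
\]
which is injective modulo $\Z^2$. On the ball we write $F=F^\circ=A\circ\iota$. We choose $r$ very large in terms of $n$. In particular, by properness, we may assume that $\phi(\{|z|\ge r/n\})$ misses the image of $\iota$.

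For $-\frac14\log n\le t\le0$, let $D_t$ be the disjoint union of the closed ball of radius $e^t$ and the circle $|z|=re^t$. Put
\begin{gather*}
N_t(\xi)=\max_{D_t}|\xi\cdot F^\circ|,\qquad a(t)=\min_{m\in\Z^2\setminus0}N_t(m),\\
\A(t)=\max_{q,q'\in D_t}\max\big(|F^\circ(q)\wedge F^\circ(q')|,\ |F^\circ(q)\wedge\overline{F^\circ(q')}|\big).
\end{gather*}
Both $\log N_t(\xi)$ and $\log\A(t)$ are convex in $t$. Let $\nu(t)$ be the left derivative of the latter.

The norm $N_t$ is the support function of the convex hull $K_t$ of the vectors $\Re(e^{i\theta}F^\circ(q))$, and $\A(t)$ is comparable to the area of $K_t$. We use two standard facts about symmetric plane convex bodies. First,
\begin{equation}\label{body}
N_t\le C\frac{\A(t)}{\A(t')}N_{t'}\le Ce^{\nu(t)(t-t')}N_{t'},\qquad t'<t .
\end{equation}
Second, the covering radius of $\Z^2$ in the norm with unit ball $K_t$ is at most $C/a(t)$.

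Apply Lemma \ref{hull} to the image of the ball under $\iota$ and to the functions $\exp(2\pi i\,m\cdot A)$. By homogeneity and continuity in $\xi$,
\begin{equation}\label{pin}
|\Im\xi\cdot A(x)|\le N_t(\xi)\quad\text{for }|\Im x|\le cn^{3/4}.
\end{equation}
For $m\ne0$, the mean of $\Im m\cdot A$ over the torus $\Im x=y$ is an affine function of $y$ with nonzero integer gradient. Hence $a(t)\ge cn^{3/4}$, \emph{whatever $A$ may be}.

\begin{lemma}\label{shear}
Given $A\in\mathcal G$ and $t\ge-\frac18\log n$, there are $A'\in\mathcal G$, a number $a$ with $cn^{3/4}\le a\le a(t)$, and $t'\in[t-C/\log a,\,t]$ such that $\nu(t')\le(\log a)^C$ for $A'$.
\end{lemma}

\begin{proof}
After a change by $GL_2(\Z)$, the coordinate $f$ realizes $a(t)$. Put $a=N_t(f)$ and $\eta=(\log a)^{-2}$. While $N_{t-\eta}(f)<a/2$, replace $t$ by $t-\eta$ and update $a$ and $\eta$. The total loss in $t$ is at most $C/\log a$, with the final value of $a$. So we may assume $N_{t-\eta}(f)\ge a/2$.

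In this proof a \emph{disk} is an affine disk, parametrized by $\D$, in the ball of radius $e^t$ or in the annulus $re^{t-1}<|z|<re^t$. A \emph{graph} is a set $g=\gamma(f)$ in a lift of the image of a disk. The lifted image of a disk meets at most one lattice translate of a given graph. If $|f'|\ge d$ at a point of $\frac34\overline\D$, there is a graph of radius $cd^2/a$ centered there.

We need the following observation.

\smallskip
$(*)$ \emph{If $\psi$ is holomorphic on a square of side $8R$, $R\ge10$, and $|\psi(w+1)-\psi(w)|\le\beta$ there, then $|\psi-l|\le CR\beta$ on the concentric square of side $7R$ for some trigonometric polynomial $l$.}
\smallskip

To see this, form $\sum_k\chi(\Re w+k)\psi(w+k)$, where the translates of $\chi$ are a partition of unity and $\chi$ is supported near the middle of the square. This function is periodic, is within $CR\beta$ of $\psi$, and has $\bar\partial$-derivative $O(\beta)$. Correct it with the kernel $\cot\pi w$ on the cylinder, and truncate the Fourier series.

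\emph{Guarded heights.} Call $\Im f$ the height. Let $R=\eta^Ca$, with an exponent fixed below. Given $l$ and $b\ge1$, call a height \emph{guarded} if there is a graph of radius $R$, centered at that height, on which $|\gamma-l|\le b$.

Put $G=g-l(f)$. Lemma \ref{landau}(b), applied with the translates of such a graph, gives
\begin{equation}\label{guard}
|G'|\le C(a/R)(b+|\Im G|)
\end{equation}
on any disk, at those points of $\frac34\overline\D$ whose height is guarded. On a graph it gives $|dG/df|\le C(b+|\Im G|)/R$ at guarded points at distance at least $R$ from the edge.

If $|f^\circ|\ge\eta^Ka$ somewhere on the circle of $D_{t-\eta/2}$, we start on that circle. Otherwise we start in the ball. Here $K$ is a large constant. In either case there is a disk centered at some $p_1\in D_{t-\eta/2}$ with $|f'(0)|\ge\eta^Ca$. On the resulting graph, $\delta(w)=\gamma(w+1)-\gamma(w)$ omits $\Z$. Let $L_1=|\Im\delta|$ at the center. After subtracting an integer multiple of $f$ from $g$, we have $|\delta|\le C(1+L_1)$ on half of the graph. So $(*)$ provides $l$ and a guarded interval $J$ about the height of $p_1$, of length at least $\eta^Ca$, with $b=Ca(1+L_1)$.

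\emph{Enlarging $J$.} Every point of the starting component of $D_{t-\eta/4}$ is reached from $p_1$ by a chain of $O(\log(1/\eta))$ disks, each centered in the inner half of the preceding one. We treat these disks in order.

Suppose the height of the center of a disk has distance $d$ from the ends of $J$. If some height on $\frac34\D$ lies outside $J$, take the largest concentric disk whose heights lie in $J$. At some boundary point $q$ the height is an end of $J$, and Harnack's inequality gives $|f'(q)|\ge d/2$. We show below how to lengthen $J$ by $R$ at that end, and we repeat this until all heights on $\frac34\D$ lie in $J$. By Harnack's inequality the heights on $\frac12\D$ then have distance at least $d/5$ from the ends. Thus always $d\ge\eta^Ca$. We fix $R$ so small that $d\ge100R$ and that the graph $\gamma$ at $q$ has radius at least $100R$.

Say the height $y_0$ of $q$ is the upper end; the other case is symmetric. Integrating \eqref{guard} along the chain gives $|\Im G(q)|\le b_1=b\exp(\eta^{-C})$. After an integer translation of $\gamma$, the function $\psi=\gamma-l$ is $O(b_1)$ on the lower half of the square of side $8R$ about $f(q)$. Its difference $\psi(w+1)-\psi(w)$ omits $\Z$, so it is $O(b_1)$ on the whole square.

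Approximate $\psi$ as in $(*)$, and let $l_1$ be the part of the approximation with negative frequencies. Since the approximation is $O(Rb_1)$ at heights between $y_0-3.5R$ and $y_0$, we have $l_1=O(Rb_1)$ at heights below $y_0-1$, while the other part is $O(Rb_1)$ at heights above $y_0-3R$. Replace $l$ by $l+l_1$ and $b$ by $CRb_1$. The old graphs still guard the heights of $J$ below $y_0-2R$, and the new one guards $[y_0-2R,y_0+R]$. The bound $|\Im G(p_1)|\le b$ also persists.

\emph{The other component.} Both $\Im f$ and $\Im G$ are harmonic on $S'$, and their values at $p_0$ are their values at the center of the ball.

If we started on the circle, the maximum principle transfers to that center both the distance $\eta^Ca$ from the ends of $J$ and the bound for $\Im G$. We then continue with chains in the ball.

If we started in the ball, $J$ now contains $[-\eta^Ca,\eta^Ca]$, with $C$ independent of $K$. By convexity $|f^\circ|\le\eta^{K/2}a$ on the circle of $D_{t-\eta/4}$, so for large $K$ all its heights are guarded. Somewhere on this circle $\Im G=\Im G(p_0)$, and we integrate \eqref{guard} from there.

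There are at most $Ca/R$ enlargements. So in the end $|G^\circ|\le(1+L_1)\exp(\eta^{-C})$ on $D_{t-\eta/4}$, after subtracting a constant from $l$ so that $l(0)=0$. In the coordinates $(f,G)$ we therefore have
\[
\A(t-\eta/4)\le(1+L_1)\exp(\eta^{-C}).
\]
The vector $(1,\delta)$ is a difference of two values near $p_1$, and the shear does not change it. Hence $\A(t-\eta/3)\ge cL_1$. Also $\A\ge1$, because $a(\cdot)$ is large. Convexity now gives $\nu(t-\eta/3)\le\eta^{-C}$.
\end{proof}

Let $n=n_j\to\infty$, with $r_j$ very large in terms of $n_j$. We usually omit the index $j$.

\begin{proposition}\label{red}
There are $A_j\in\mathcal G$ and $t_j\in[-C,0]$ such that, with $\nu=\nu(t_j)$, one of the following holds:

(a) $\nu$ is bounded;

(b) $\nu\to\infty$ and, with $\ell=\log^2\nu$, we have $\nu(t_j-1/\ell)\ge\nu/2$ and $a(t_j)\ge\exp(\nu^c)$.
\end{proposition}

\begin{proof}
Start with the identity and $t=0$, and continue while $\nu$ exceeds a large constant. If the first inequality in (b) fails, replace $t$ by $t-1/\ell$. If the second fails, with $c$ small, apply Lemma \ref{shear}. Each move at least halves $\nu$. The loss in $t$ is $1/\log^2\nu$ for the first move. For the second it is at most $C\min(1,\nu'^{-c})$, where $\nu'$ is the new value. So the process ends, with bounded total loss.
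\end{proof}

\section{Sheets at the Largest Scale}

Let $\Sigma_j$ be the preimage in $\C^2$ of $A_j(\phi(S'))$. Given a frame, put
\[
m(\rho)=\max_{|z|=\rho}|\widetilde F^\circ|,
\]
and let $\rho(s)$ be the large radius at which $m=s$.

\begin{proposition}\label{top}
After composing $A_j$ with elements of $GL_2(\Z)$, there are frames, numbers $s^*\to\infty$ and radii $\rho^+\to\infty$ with the following properties.

(i) There are sheets of slope $o(1)$ at all $y$ with $\epsilon_js^*\le|y|\le s^*$, where $\epsilon_j\to0$.

(ii) $W=o(s^*)$ uniformly on $S_{\rho^+}$, and $\widetilde A_j=o(s^*)$ on compact subsets of $\C^2$.

(iii) Let $s_*\ge10^4$ be the least number such that there are sheets at all $y$ with $s_*<|y|<s^*$. Put
\[
V=\min\Big(\log\Big(e+\frac{|W|}{s_*}\Big),\ \log\frac{s^*}{|W|}\Big),\qquad
E_j=\max_{S_{\rho^+}}\frac{\|d\widetilde F\|}{(s_*+|W|)V},
\]
where the norm refers to the hyperbolic metric of $S_{\rho^+}$. If $m(\rho)=o(s_*)$ for every fixed $\rho$, then $E_j\to\infty$.
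\end{proposition}

\begin{proof}
We begin with two remarks.

First, \emph{the hypotheses of Lemma \ref{tube} cannot hold for $F$ on a subball of some $D_t$ on which $|\widetilde F^\circ|\le M^{1.1}$.} Indeed, the hull of the image of the ball has a volume that does not depend on $A_j$. So $M$ and $L$ would be bounded in terms of $n$. The same would be true of $DA_j(0)$, and of its inverse, since the determinant is $\pm1$. But \eqref{schwarz} gives $|F'(p_0)|\le C(n)/r$. This is impossible if $r$ was chosen large enough.

Second, $\Psi=\log\log(e+|W|/s_*)$ is $CE_j$-Lipschitz for the hyperbolic metric. Under the hypothesis of (iii), $\rho_*=\rho(s_*)\to\infty$. By \eqref{schwarz}, $\Psi$ varies by a definite amount on $\rho_*\le|z|\le C\rho_*$. If $\rho^+/\rho_*\to\infty$, the hyperbolic diameter of this annulus tends to $0$, and so $E_j\to\infty$.

\emph{Case (a).} Put $t'=t_j-\frac18\log n$, and choose $B_j\in GL_2(\R)$ so that $B_jK_{t'}$ is comparable to the unit disk. Rescale the two components of $D_{t'}$ to radius $1$. By \eqref{body} and \eqref{schwarz}, $B_jF^\circ$ converges to polynomial maps on $\C^2$ and on $\C$, both vanishing at $0$.

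By Lemma \ref{limit}(b) each image lies in a line; for $\C^2$, apply it to polynomial curves through three points. By Lemma \ref{limit}(a) both lie in the same line. This line is not real, because the limit body has interior. Use the frames of its preimages under $B_j$. Then $\widetilde F^\circ/s_j$ has a nonzero limit with $v=0$, for some $s_j\ge c\,a(t')\to\infty$.

By the first remark the limit on $\C^2$ is zero. So the limit on $\C$ is $(U,0)$ with $U$ a nonconstant polynomial. It has inverse branches near all large values. Take $s^*=k_js_j$ and $\rho^+=\rho(\sqrt{k_j}\,s_j)$, where $k_j\to\infty$ slowly. Then (i) holds, (ii) follows from \eqref{pin}, and (iii) follows from the second remark.

\emph{Case (b): a spiral.} Write $t=t_j+x/\nu$ with $-\ell^5\le x\le0$. On this range $a(t)\ge e^{2\ell^5}$ by \eqref{body}, and $\A$ grows by a factor at least $e^{\ell^5/2}$. Take a real basis in which the norm at $x=-\ell^5$ is comparable to the standard one. One of its members, which we now call $f$, grows by a factor at least $ce^{\ell^5/4}$.

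By convexity and \eqref{body}, the slope of $\log N(f)$ in $x$ lies in $[1/10,C]$ on an interval of length $c\ell^5$. On some subinterval $|x-x_0|\le\ell^2$ it is therefore $\kappa+O(\ell^{-3})$. Normalize so that $N(f)=1$ at $x_0$, and let $q$ be a point where this maximum is attained. The function $e^{-\kappa\zeta}f^\circ(e^{\zeta/\nu}q)/f^\circ(q)$ equals $1$ at $0$ and has modulus at most $e^{C/\ell}$ for $|\zeta|\le\ell^2$. So it is $1+O(1/\ell)$ on half of that disk.

Hence $\xi=\log(f^\circ/f^\circ(q))$ is a coordinate on this curve for $|\xi|\le c\ell^2$. Choose a real linear function $g$ so that $N(\alpha f+\beta g)\asymp|\alpha|+|\beta|$ at $x_0$. In these coordinates the lattice has covering radius at most $e^{-\ell^5}$, and $|g^\circ|\le e^{C\ell^2}$ on the curve.

Let $\sigma=dg/df$ on the curve and $b=e^{-\ell^3}$. For real $y$ with $|y|\le e^{C\ell^2}$, choose a lattice vector $(\lambda_1,\lambda_2)$ nearest to $e^{-\ell^4}(1,y)$. Writing the curve locally as $g=\gamma(f)$, we see that
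\[
\frac{\gamma(f+\lambda_1)-\gamma(f)-\lambda_2}{\lambda_1}=\sigma-y+O(b)
\]
has no zeros. Larger real values are omitted by $\sigma$ itself. Put $\sigma_0=\sigma(0)$ and $\Lambda=b+|\Im\sigma_0|$. Lemma \ref{landau}(b) gives $|\sigma-\sigma_0|\le C\Lambda/\ell$ for $|\xi|\le100\ell$. With $G=(g-f\Re\sigma_0)/\Lambda$, integration from $\xi=-20\ell$ gives
\begin{equation}\label{spiral}
G^\circ=c_0+\Big(i\,\frac{\Im\sigma_0}{\Lambda}+O(1/\ell)\Big)f^\circ,\qquad|\Re\xi|\le20\ell,\quad|\Im\xi|\le10 .
\end{equation}

Let $e^{-10\ell}\le R\le e^{10\ell}$, and let $t$ be the parameter at which $N_t(f)=R$. The curve contains a graph over $|f^\circ-10R|<5R$ on which $|G^\circ-c_0|\le CR$. Its lattice translates allow us to apply Lemma \ref{landau}(b) to $G^\circ-i\Im c_0$, with $CR$ in place of $b$, both on the ball and on $re^{t-1}<|z|<re^t$. The points we need to compare within each of these domains are at Kobayashi distance $O(\log\nu)$. The two domains are linked through $p_0$ by the maximum principle, as in Lemma \ref{shear}. Since $\Im G(p_0)=0$, we get $|\Im c_0|\le\nu^Ce^{-10\ell}$ and
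\begin{equation}\label{glob}
N(G)\le\nu^CN(f)\qquad\text{whenever }e^{-9\ell}\le N(f)\le e^{9\ell}.
\end{equation}
In particular $\Lambda\ge\nu^{-C}$, and so $|\Im\sigma_0|/\Lambda\to1$.

Use the frame of the direction $dG/df=\pm i$ that occurs in \eqref{spiral}. Let $s_0$ be the length of the vector $(f,G)=(1,0)$ in this frame. By \eqref{glob} and the lower bound for $a$, we have $s_0\ge e^{\ell^5}$. The first remark, with $M=s_0$ and a subball of radius $c/\nu$, shows that $q$ is not in the ball. So the spiral lies in $\Sigma_j$. It supplies sheets of slope $o(1)$ for $s_0e^{-6\ell}\le|y|\le s_0$.

Put $s^*=s_0e^{-\ell}$ and $\rho^+=\rho(s_0e^{-2\ell})$. Then (i) holds, and (ii) follows from \eqref{glob} and \eqref{pin}.

\emph{Case (b): proof of (iii).} By the second remark we may assume $\rho^+/\rho_*$ is bounded. Put $D=\log(s^*/s_*)\ge5\ell$. By \eqref{glob} and convexity, $\log m$ has slope at most $C\nu$ in $\log\rho$ for $\rho\le\rho^+$. Call $\log(\rho^+/|z|)$ the \emph{depth} of a point. By \eqref{schwarz} there is a point $q_2$ of depth at least $cD/\nu$ with $|W|\ge cs_*e^{D/2}/\nu$. Thus $\Psi(q_2)\ge\log D-C$.

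Suppose $D\ge\nu/(100\ell)$. Then $q_2$ is within hyperbolic distance $O(\log\ell)$ of the circle $|z|=\rho_*$, where $\Psi$ is bounded. Since $\log D/\log\ell\to\infty$, we get $E_j\to\infty$.

Now suppose $D<\nu/(100\ell)$. Put $s_1=\nu^{10}s_*$ and $\rho_1=\rho(s_1)$. Let $w$ be the maximum of $|W|$ on $|z|=\rho_1e^{1/\nu}$, so that $w\ge cs_1/\nu$. Moving inward from the maximum point and using \eqref{schwarz}, we find a point where $w/2\le|W|\le w$ and $|z\widetilde F'|\ge cw$. Lemma \ref{trans}, on a disk of radius $c|z|/\nu^2$, gives $|v'|\le|u'|/2$ there. Cauchy's estimate then shows that $\A$, computed in the frame, is at least $s_1^2\nu^{-5}$ at the radius $\rho_1e^{2/\nu}$.

At the radius $\rho^+$ it is at most $s_0^2$, so it grows by a factor at most $e^{3D}$ in between. Its logarithmic slope is at least $\nu/2$ down to depth $1/(2\ell)$. Hence $\rho_1$ has depth at most $CD/\nu$. So $q_2$ is at bounded distance from the circle $|z|=\rho_1$, on which $\Psi\le\log\log\nu+C$. Since $D\ge\log^2\nu$, again $E_j\to\infty$.
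\end{proof}

\section{Sheets at All Smaller Scales}

A \emph{limit at scale $s_j$} is a nonconstant locally uniform limit of curves in $\Sigma_j$, written in the frames of Proposition \ref{top}, translated by real vectors and divided by $s_j$. At scale $1$ we translate only by lattice vectors. Lemma \ref{limit} applies whenever $s_j\to\infty$.

We may assume that $\Gamma_j$ converges to a closed group $\Gamma_\infty$. This is a lattice if $L_j$ is bounded, and is $\R+i\Z$ if $L_j\to\infty$. Isolated zeros persist under approximation, so limits at scale $1$ satisfy \eqref{iso} for the translations $(\bar\lambda,\lambda)$, $\lambda\in\Gamma_\infty$.

We shall use Ahlfors' islands theorem \cite[Ch.~5]{mf}.

\begin{thma}
Given three bounded Jordan domains with disjoint closures, every nonconstant entire function maps some domain conformally onto one of them.
\end{thma}

\begin{proposition}\label{all}
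If $s_j\to\infty$ and $s_j=o(s^*)$, then, along a subsequence, for all but countably many $y$ there is a limit at scale $s_j$ with a regular point at which $W=y$ and the slope is $0$. Moreover, one of the following holds.

(L) There is a limit $(U,\mathrm{const})$ at scale $1$, with $U$ entire, obtained from maps of disks of radii tending to infinity into $S'$.

(A) The differentials $du,dv$ of $\widetilde F$ converge on $S'$. The limit of $dv$ is holomorphic on $S$, and that of $du$ has a pole at $p$.
\end{proposition}

\begin{proof}
\emph{Step 1: there is a limit at scale $s_*$ defined on $\C$ or on $S'$.} If $E_j$ is bounded, then $W/s_*$ is locally bounded on $S'$, since $W(p_0)=0$. By Proposition \ref{top}(iii) we get a nonconstant limit there, possibly with real periods.

If $E_j\to\infty$, pass to the universal cover of $S_{\rho^+}$ and rescale at a point where the maximum is attained. We get curves $\psi_j$ on expanding disks with
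\begin{equation}\label{brody}
|\psi_j'|\le(1+o(1))(s_*+|W|)V
\end{equation}
on compact sets, and with $|\psi_j'|=(s_*+|W|)V$ at $0$. Put $T=V(0)$. Then $e^{-C|z|}T\le V\le e^{C|z|}T$. If $T$ is bounded, Proposition \ref{top}(ii) gives the required limit.

Suppose $T\to\infty$, and work on a compact set. Let $\sigma=\mu(\sqrt{s_*s^*})$. By \eqref{a2}, $|\mu(W)-\sigma|\le Ce^{-cT}$. Lemma \ref{trans} on disks of radius $c/T$ gives $|v'-\sigma u'|\le CT|W|e^{-cT}$. Put
\[
\widehat W=W+\bar\sigma\overline W=(u-\bar\sigma v)-\overline{(v-\sigma u)},\qquad
Q=\frac{u'-\bar\sigma v'}{T\widehat W}.
\]
Then $|Q|\le C$, $|Q(0)|\ge c$ and $\bar\partial Q=O(Te^{-cT})$. So $Q$ tends locally uniformly to a nonzero entire function. The function $h=T^{-1}\log|\widehat W/\widehat W(0)|$ satisfies $2\partial h=Q+o(1)$, so it tends to a nonconstant harmonic function on $\C$. But since $s_*<|W|<s^*$, the definition of $T$ shows that this limit is at least $-1$ everywhere or at most $1$ everywhere. This is impossible.

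\emph{Step 2: the case $s_*\to\infty$.} By Lemma \ref{limit} the limit lies in a line. Since $W$ is unbounded on it, comparison with the sheets shows that its slope $\mu_0$ satisfies $|\mu_0|\le\varepsilon_0$. Then $W$ omits at most one value. So all limits of sheets at this scale have slope $\mu_0$, and $\delta_-\to0$. Also $\delta_+\to0$, and $\mu\to0$ near $s^*$. Summing \eqref{a2} gives $\mu_0=0$. After a real translation the limit is $(U,0)$, with $W=U$.

We claim that $U$ has a zero. On $S'$ it vanishes at $p_0$. On $\C$, suppose $U=e^h$. Apply Theorem A to $h$ and three branches of the logarithm of the disk $|u-y|<|y|/2$. We see that $U$ has an inverse branch on this disk for every $y\ne0$. By compactness, for large $j$ there are sheets at all $y$ with $s_*/2\le|y|\le2s_*$. This contradicts the definition of $s_*$.

The zero of $W$ persists under approximation. Centering there, we get curves $\psi_j$ on $\overline\D$, real translates of curves in $\Sigma_j$, with $\psi_j(0)=0$ and $\psi_j/s_*\to(U,0)$. We may assume $U'\ne0$ for $0<|z|\le1$. By the three circles theorem, $\log\max_{|z|=\varrho}|\psi_j|$ has bounded slope in $\log\varrho$ for $\varrho\le1/2$. So for every $s_j$ with $1\le s_j=o(s_*)$ there are $\varrho_j\to0$ such that $\psi_j(\varrho_jz)/s_j$ tends to a nonconstant polynomial curve $\psi$.

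This curve lies in a line. For $s_j\to\infty$ use Lemma \ref{limit}. For $s_j=1$, let $P=0$ be its equation. By \eqref{iso}, $P(\psi(z)+x)$ is independent of $z$ for all translations $x$ from $\Gamma_\infty$. These are Zariski dense in $\C^2$, so the same holds for all $x$. Thus $\psi'$ has a constant direction.

The slope is $0$. To see this, write
\[
\frac{u_j'+v_j'}{u_j'-v_j'}=(1+o(1))\prod_{i=1}^k\frac{z-\alpha_i}{z-\beta_i}\quad\text{on }\D,
\]
where $k$ is fixed and $\alpha_i,\beta_i\to0$. The $\alpha_i,\beta_i$ fall into finitely many orders of magnitude. Rescale successively at those much larger than $\varrho_j$, starting with the largest, and finally at $\varrho_j$. At the first stage the limit is a rational function equal to $1$ at $\infty$. It is constant, since the limit curve lies in a line. So the limit at the next stage is again $1$ at $\infty$, and so on.

This proves (L), and it proves the first assertion for $s_j=O(s_*)$. For $s_j/s_*\to\infty$ the first assertion follows from \eqref{a2}, whether or not $s_*$ is bounded.

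\emph{Step 3: the case of bounded $s_*$.} Now Step 1 gives a limit at scale $1$. By \eqref{a2}, $\limsup_j|\mu(y)|\le C|y|^{-3/4}$, locally uniformly for large $y$. Inserting this in \eqref{a1} gives $\limsup_j\delta_k\le Ck2^{-k}$. Hence
\begin{equation}\label{mu}
\limsup_j|\mu(y)|\le C\frac{\log|y|}{|y|}.
\end{equation}
For the limit curve write $V=\log(e+|W|)$.

Suppose first that $E_j$ is bounded. Then $\log V$ is Lipschitz for the hyperbolic metric of $S'$. Thus $V\le(\log|z|)^C$ near $p$. Also $W\to\infty$ at $p$, because $W$ is unbounded and the circles $|z|=\rho$ have bounded length. Lemma \ref{trans} on disks of radius $c|z|/V$, together with \eqref{mu}, gives $|zv'|\le CV^2$. So $v$ has a removable singularity at $p$, and $u=W+\bar v$ has a pole. This is (A).

Suppose finally that $E_j\to\infty$. The limit is entire, and $|u'|+|v'|\le C(1+|W|)V$ by \eqref{brody}. As before, $|v'|\le CV^2$. Therefore
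\[
\partial\bar\partial\log(1+|W|^2)=\frac{|u'|^2+|v'|^2+2\Re(\overline W^2u'\overline{v'})}{(1+|W|^2)^2}\le C .
\]
So the mean of $|v'|^{1/2}$ on $|z|=\rho$ is $O(\rho^2)$, and $v'$ is a polynomial. If $v'$ were not constant, then $|W|$, and hence $|u|$, would exceed $\exp(c|z|^{1/2})$ for all large $z$. No entire function does this. So $v'$ is constant, and (L) holds if this constant is zero.

Otherwise we may take $v=z$. Let $\lambda$ range over a lattice contained in $\Gamma_\infty$, and put $u_\lambda=u(z+\lambda)-\bar\lambda$. By \eqref{iso}, each difference of two such functions is zero-free or identically zero. By Picard's theorem, all the differences are constant multiples of one zero-free function. Lattice translations multiply this function by constants, so we may take it to be $e^{\alpha z}$. (If all differences vanish, take $\alpha=0$.)

Then $u'-\alpha u$ has the increments $-\alpha\bar\lambda$. Its derivative is elliptic and entire, so it is affine, and this forces $\alpha=0$. Hence $u'$ is elliptic and $u$ is affine. Now Lemma \ref{trans} applies on disks of radius $c|W|$. Letting $W\to\infty$ and using \eqref{mu} gives $v'=0$, a contradiction.
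\end{proof}

\section{Normality and the Proofs of Theorems \ref{t1} and \ref{t2}}

Let $\Sigma_0$ be the preimage of $\phi(S')$, so that $\Sigma_j=A_j(\Sigma_0)$.

\begin{lemma}\label{normal}
The maps $\widetilde A_j$ are locally uniformly bounded on $\C^2$.
\end{lemma}

\begin{proof}
Suppose the maximum of $|\widetilde A_j|$ on some ball of radius $\rho\ge1$ tends to infinity. Let $d_k$ be the increment of $\log\rho$ over which the maximum grows from $2^k$ to $2^{k+1}$. Then $d_k\le\log2$ by the Schwarz lemma. Starting from the first level beyond the given ball, take the first $k$ with $d_{k+1}\ge\max(d_k/2,\,2^{-k/20})$. The preceding increments have bounded sum. So $k$ exists, and the corresponding radius is bounded.

Put $M=2^{k+1}$ and $d=d_{k+1}$, and let $x$ be a point where the maximum $M$ is attained. Then $M\to\infty$, and $M=o(s^*)$ by Proposition \ref{top}(ii). The curves $\widetilde A_j(e^{dz}x)/M$ are bounded by $2$ on $\Re z<1$. They have norm $1$ at $z=0$ and norm at most $1/2$ at $z=-2$. So they have a nonconstant limit.

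In a fixed ball, a line through $0$ either lies in $\Sigma_0$ or meets it in a bounded number of points. (Restrict a defining function to these lines, divide out the factors that vanish on whole lines, and use compactness of the set of directions.) So Lemma \ref{limit}(a) applies to our limit off a finite set. By Proposition \ref{all} its slope is $0$ at uncountably many points, hence everywhere.

Now Lemma \ref{tube} applies to $A_j$ on a ball of radius $cd\ge cM^{-1/20}$. It shows that the hull of the image under $A_j$ of a fixed compact set has volume tending to infinity. But this volume does not depend on $j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
By Lemma \ref{normal}, $\widetilde A_j$ converges to an entire map $(u,v)$. Its increments under the two generators of $\Z^2$ are real vectors $(\bar\lambda_k,\lambda_k)$ with
\[
|\Im(\bar\lambda_1\lambda_2)|=\lim1/L_j .
\]
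The function $f=(u-v)/2i$ has a nonzero integer increment. So neither $f$ nor $v$ is constant.

Suppose $L_j\to\infty$. In case (A) the periods of the holomorphic differential $dv$ on $S$ lie on one real line, so this differential vanishes. Hence in both cases there is a limit $(U,c)$ at scale $1$, and $U$ omits at most one value.

By Picard's theorem the real hypersurface $\{\Im v=\Im c\}$ in $\C^2$ is not empty. The function $W$ is not constant on any open part of it, since otherwise $f$ would be constant. So we can choose a point on it, outside $\Sigma_0$, at which $W+\bar c$ is a value of $U$. Take a small disk through this point that misses $\Sigma_0$ and on which $v$ is not constant. Its image has an isolated intersection with a translate of $(U,c)$ by an element of $\R\subset\Gamma_\infty$. Then for large $j$ its image under $A_j$ meets $\Sigma_j$, which is false.

Thus $L_j$ is bounded, $\tau_j\to\tau$, and $A_j\to A$. The map $A$ has Jacobian $\pm1$ and is a limit of automorphisms, so it is injective on $X$.

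Case (L) cannot occur. Indeed, $v$ takes some value $c+\lambda$ with $\lambda\in\Gamma_\infty$, and $A$ is open. So the image of $A$ contains an open piece of the limit line. Let $h_j$ be the maps of expanding disks into $S'$ that produce this line. On some fixed subdisk, $\phi\circ h_j$ converges to a nonconstant map into $X$. Since $\phi$ is proper and injective, $h_j$ converges there to a nonconstant map into $S'$. This contradicts the Schwarz--Pick lemma, because $S'$ has positive genus and is therefore covered by the disk.

So (A) holds. The components $\alpha,\beta$ of $d(A\circ\phi)$ are meromorphic on $S$ with their only pole at $p$, and $\beta-\tau\alpha$ is holomorphic. If it vanished, all periods of $\alpha$ and $\beta$ would vanish, since they are real. Then $\int\alpha$ would be an injective function on $S'$, which is impossible in positive genus.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
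The periods of $\beta-\tau\alpha$ lie in $\Z+\tau\Z$. Its integral is therefore a nonconstant holomorphic map $S\to\C/(\Z+\tau\Z)$. By the Riemann--Hurwitz formula, the surfaces of genus $g\ge2$ that admit such a map form countably many families of dimension at most $2g-2$. The moduli space has dimension $3g-3>2g-2$.
\end{proof}

\section{Examples}

\noindent{\bf Example 1.} Every once-punctured torus does embed properly, so the bound $g\ge2$ in Theorem \ref{t1} is sharp. Let $\zeta$ be the Weierstrass zeta function of $\Z+\tau\Z$, and let $\eta_1=\zeta(z+1)-\zeta(z)$. Put
\[
f(z)=\frac{\zeta(z)-\eta_1z}{2\pi i},\qquad g(z)=z+\tau f(z).
\]
By Legendre's relation the periods of $(f,g)$ are $(0,1)$ and $(-1,0)$. Since $g-\tau f=z$, the map $(e^{2\pi if},e^{2\pi ig})$ is an injective immersion of the punctured torus. It is proper because $f$ has a pole and $\tau$ is not real. This is a section of Serre's bundle. Composing it with shears gives proper embeddings of arbitrarily fast growth, so the map $A$ in Theorem \ref{t2} cannot be omitted.

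\bigskip

\noindent{\bf Example 2.} The curve $y^2=x^5-1$ is properly embedded in $\C^2$. It has genus two and one point at infinity. Its Jacobian has complex multiplication by $\mathbb Q(e^{2\pi i/5})$, a field with no imaginary quadratic subfield, and is therefore simple. So the curve covers no elliptic curve. By Theorem \ref{t1} it has no proper injective holomorphic map into $\C^*\times\C^*$, although by \cite{aw} it has a proper holomorphic immersion there.

\end{document}
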